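\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pm}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\vs}{\varsigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The outcome of weak selection in the two-dimensional voter model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study spin systems on $\Z^2$ whose flip rates differ from those of the voter model by a small finite range term that vanishes on the two constant configurations. No monotonicity or symmetry of this term is assumed. In three or more dimensions such systems are described by a theory of Cox, Durrett and Perkins, which does not extend to the plane because the planar voter model clusters. We show that in the plane the outcome is decided by two explicit linear functionals $\Theta$ and $\Gamma$ of the perturbation. If its size is $\eps$, then type $1$ takes over when $\Theta\log^2(1/\eps)$ exceeds $\max(\Gamma,0)$ by a fixed margin, and the types coexist when $\Gamma$ exceeds $|\Theta|\log^2(1/\eps)$ by a fixed margin. We also estimate the probability that finitely many mutants take over. As applications, we prove the $b/c>k$ rule for the evolution of cooperation on the square lattice, and we find the sharp width of the coexistence region of the planar Lotka--Volterra model near the voter point.
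\end{abstract}

\section{Introduction}

The frequency of one of two competing types is often modeled by the equation
\begin{equation}\label{rd}
\partial_tu=\tfrac12\nabla^2u+f(u),\qquad f(0)=f(1)=0 .
\end{equation}
Its long time behavior depends on the shape of $f$, see \cite{AW}. If $f>0$ on $(0,1)$, the state $1$ spreads. If both $0$ and $1$ are unstable, the two types persist together. If both are stable and $f$ has one interior zero, the sign of $\int_0^1f$ picks the winner.

Random reproduction can erase these distinctions. Mueller, Mytnik and Ryzhik \cite{MMR} added a strong Wright--Fisher noise to \eqref{rd} on the line. They showed that, to leading order, $f$ affects the front speed only through one number $c_f$. This number is the mean of $\int f(w(x))\,dx$ under the stationary law of the interface of the neutral equation, the one with $f=0$. Their proof computes the effect of the drift over one time window from the neutral model, and then restarts the system. We use this idea in the plane. There the white noise equation is not available, and its role is played by the voter model.

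\subsubsection*{Perturbations of the voter model}

Let $p$ be a symmetric irreducible probability on $\Z^2$ with $p(0)=0$ and covariance $\vs^2I$, supported in $\Lambda=[-R,R]^2\cap\Z^2$. Let $\cH$ be the space of functions of $\xi\in\{0,1\}^{\Z^2}$ that depend only on the sites in $\Lambda$ and vanish when $\xi$ is constant on $\Lambda$. We write $f_x$ for the translate of $f$ to the site $x$. The flip rate of the voter model at the origin is
\[
c(\xi)=\sum_zp(z)\1\{\xi(z)\ne\xi(0)\}.
\]
We consider the process $\xi_t$ in which the site $x$ flips at rate
\begin{equation}\label{rates}
c_x(\xi)+\eps r_x(\xi),\qquad r\in\cH,\quad |r|\le1,\quad c+\eps r\ge0 .
\end{equation}
The function $r$ may depend on $\eps$. The drift that it adds to $\xi(0)$ is $\eps F$, where $F=(1-2\xi(0))r$. We say that the $1$'s \emph{take over} if
\[
\liminf_{t\to\infty}\frac1t\inf\{|x|:\xi_t(x)=0\}>0 .
\]
The types \emph{coexist} if there is a translation invariant stationary law under which both occur infinitely often, almost surely.

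This class contains the Lotka--Volterra model of Neuhauser and Pacala \cite{NP} near its neutral point, and spatial games with weak selection \cite{OHLN}. On $\Z^d$ with $d\ge3$, Cox, Durrett and Perkins \cite{CDP} averaged $F$ over the nontrivial equilibria of the voter model. They obtained an equation like \eqref{rd} in the limit, and deduced criteria for takeover and for coexistence. See \cite{D14} for applications to games.

In the plane there are no such equilibria, and much less is known. For the Lotka--Volterra model, Cox and Perkins \cite{CP08} proved survival, and Cox, Merle and Perkins \cite{CMP} proved coexistence in a thin region. Cox and Perkins \cite{CP24} proved complete convergence for a class of monotone cancellative perturbations. These works use super-Brownian limits at low density, and they show that a type persists. To our knowledge, it has remained open to show that a type is eliminated in the plane, apart from cases such as the biased voter model \cite{BG}, where the drift has a sign in every configuration.

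To state our results, put $\sigma=2\xi-1$ and $\sigma_A=\prod_{z\in A}\sigma(z)$, and expand $f\in\cH$ as $f=\sum_{A\subset\Lambda}f_A\sigma_A$. Let $B^z$ be independent rate one random walks with steps $p$, started at the sites $z$. Let $p_t$ be their transition function and $\fa(z)=\int_0^\infty(p_t(0)-p_t(z))\,dt$ their potential kernel. Given a finite set $A$, run the walks $B^z$, $z\in A$, and remove two of them whenever they meet. Let $A_t$ be the set of surviving positions, and let $\rho$ be the first time at which $|A_t|\le2$. Set $\fa(\{y,z\})=\fa(y-z)$ and $\fa(\emptyset)=0$. With $\ell=\log(1/\eps)$, define
\begin{equation}\label{consts}
\Theta(f)=-2\sum_{|A|\text{ even}}f_A\,\bE\,\fa(A_\rho),\qquad
\Gamma(f)=\frac{\ell^3}{\pi\vs^2}\sum_{|A|\text{ odd}}f_A\,\bP(|A_{1/\eps}|\ge3).
\end{equation}
Both are bounded on the unit ball of $\cH$, uniformly in small $\eps$, as we will see in Section~\ref{sec:avg}. We write $\Theta=\Theta(F)$ and $\Gamma=\Gamma(F)$. The number $\Theta$ is the planar analog of $c_f$: it is the mean drift per unit of interface in the neutral model. Exchanging the types changes $(\Theta,\Gamma)$ to $(-\Theta,\Gamma)$.

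\begin{theorem}\label{main}
For each $\eta>0$ there is $\eps_0=\eps_0(p,R,\eta)>0$ such that the following holds for all $\eps<\eps_0$ and all $r$ as in \eqref{rates}.

(i) If $\ell^2\Theta\ge\max(\Gamma,0)+\eta$, then, from any initial state, almost surely the $1$'s either vanish in finite time or take over. In particular, they take over if there are infinitely many of them at time $0$, and every stationary law is a mixture of the two constant states.

(ii) If $\ell^2|\Theta|\le\Gamma-\eta$, then the types coexist.
\end{theorem}

Thus, for fixed $r$ with $\Theta\neq0$, one type wins for all small $\eps$, whatever the form of the frequency dependence. The three cases of \eqref{rd} reappear only when $\Theta$ is of order $\ell^{-2}$. The theorem leaves out the points $(\ell^2\Theta,\Gamma)$ that are within order $\eta$ of the phase boundaries. In particular, we do not treat the balanced bistable case $\Theta=0$, $\Gamma<0$.

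The second result is a version of Kimura's fixation formula.

\begin{theorem}\label{kimura}
Let $\eta>0$ and $\theta_\pm=\Theta\pm(|\Gamma|+\eta)\ell^{-2}$. If $\eps<\eps_0(p,R,\eta)$ and $\theta_->0$, then the conclusion of Theorem~\ref{main}(i) holds. Moreover, from any initial state with exactly $n<\infty$ sites of type $1$,
\[
1-e^{-2\eps\theta_-n}\le\Pm(\text{the $1$'s take over})\le1-e^{-2\eps\theta_+n}.
\]
\end{theorem}

We give two applications. In the death--birth game with payoff matrix $G$, the site $y$ has payoff $\pi(y)=\sum_zp(z)G_{\xi(y)\xi(y+z)}$. Each site $x$, at rate one, copies a site $y$ chosen with probability proportional to $p(y-x)(1+w\pi(y))$. Put $q=\sum_zp(z)^2$ and
\[
S=\tfrac12\big[(1+q)(G_{11}-G_{00})+(1-q)(G_{10}-G_{01})\big].
\]

\begin{cor}\label{games}
If $S>0$, then the conclusion of Theorem~\ref{main}(i) holds for all small $w>0$. A single $1$ takes over with probability $(1+o(1))wS$ as $w\to0$. If $S<0$, the same is true of the $0$'s, with $|S|$ in place of $S$.
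\end{cor}

This is the rule of Tarnita et al.\ \cite{TOAFN}. Suppose that $p$ is uniform on $k$ sites, and that cooperators pay a cost $\mathsf c$ to give a benefit $\mathsf b$. Then $S=\mathsf b/k-\mathsf c$, and we obtain the rule $\mathsf b/\mathsf c>k$ predicted by Ohtsuki et al.\ \cite{OHLN}. It was proved in \cite{CDP} for $\Z^d$ with $d\ge3$, and by Chen \cite{Chen} for finite regular graphs when $w\to0$ before the graph grows.

In the Lotka--Volterra model, a site of type $i$ flips at rate $n_{1-i}(n_i+\alpha_in_{1-i})$, where $n_j$ is the $p$-weighted fraction of its neighbors of type $j$. Choose $e,e'$ independently from $p$. Let $K_3>0$ be the limit of $(\log t)^3$ times the probability that independent walks from $0,e,e'$ have no collision during $[0,t]$. This limit exists by \cite{CMP}.

\begin{cor}\label{lv}
Let $\eta>0$, $\eps=\max_i|\alpha_i-1|$ and $\beta=K_3(2-\alpha_0-\alpha_1)/(2\pi\vs^2)$. For small $\eps>0$, the conclusion of Theorem~\ref{main}(i) holds if $\ell^2(\alpha_0-\alpha_1)\ge\max(\beta,0)+\eta\eps$. The types coexist if $\ell^2|\alpha_0-\alpha_1|\le\beta-\eta\eps$.
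\end{cor}

Coexistence in a region of this shape is the theorem of \cite{CMP}. The first statement shows that the constant above cannot be improved. It also covers the side $\alpha_0,\alpha_1>1$, where the mean field model is bistable.

Let us compare the proof with \cite{MMR}. We keep the averaging over the neutral interface and the restarts. The two tools used there, Girsanov's theorem and the comparison principle, are not available, since \eqref{rates} need not be absolutely continuous with respect to the voter model, and need not be monotone. Instead, we add to the number of $1$'s a correction computed from the neutral model, which replaces the drift by its neutral average. This is a perturbed test function in the sense of \cite{PSV}. Exponentially weighted counts go back to \cite{GS}. The passage from a reaction-diffusion limit to a block argument follows the scheme of \cite{D95,CDP}.

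Section~\ref{sec:avg} contains the estimate on the voter model that underlies the rest. Theorem~\ref{kimura} is proved in Section~\ref{sec:kimura}. Section~\ref{sec:rd} derives a reaction-diffusion limit for $\Theta=O(\ell^{-2})$, which gives the two parts of Theorem~\ref{main} in Sections~\ref{sec:take} and~\ref{sec:coex}. The corollaries are proved in Section~\ref{sec:ex}.

\section{Averaging over the neutral interface}\label{sec:avg}

We write $|x|$ for the $\ell^1$ norm and $\la\phi,f\ra=\sum_x\phi(x)f_x$, and we use the same brackets for functions on $\Z^2$. Let $Pg=p*g$ and $\Delta=P-I$, so that $\Delta\fa=\delta_0$. The symbol $\nabla$ denotes a lattice gradient. The constants $C$ and $c_0$ are positive and do not depend on $\eps$. All $o(1)$ terms are uniform in the configuration and the weights.

We use the following standard estimates \cite{LL}: $p_t(0)\sim(2\pi\vs^2t)^{-1}$, $\fa(z)\le C\log(2+|z|)$, $p_t(z)\ge c_0/t$ for $|z|\le2\sqrt t$ and large $t$, and
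\begin{gather*}
p_t(z)\le C\min(t^{-1},|z|^{-2}),\qquad 0\le p_t(0)-p_t(z)\le C|z|^2(1+t)^{-2},\\
\|\nabla p_t\|_1\le Ct^{-1/2},\qquad \|\partial_tp_t\|_1\le Ct^{-1}.
\end{gather*}
By \cite[Proposition 1.3]{CMP}, the probability that $n$ walks from fixed distinct sites have no collision by time $t$ is asymptotic to a positive constant times $(\log t)^{-\binom n2}$. Hence, for $A\subset\Lambda$ and $t\ge2$,
\begin{equation}\label{noncoll}
\bP(|A_t|\ge n)\le C(\log t)^{-\binom n2},\qquad n=2,3,4 .
\end{equation}
This bounds $\Gamma(f)$. For even $|A|$ it gives $\bP(\rho>t)\le C(\log t)^{-6}$. The diameter of $A_\rho$ then has a tail of the same form, so that
\begin{equation}\label{a2}
\bE\,\fa(A_\rho)^2\le C .
\end{equation}

Set
\[
\tau=\eps^{-1}\ell^{-12},\qquad\gamma_0=\tau^{-1/2}\ell^{-4}.
\]
A weight $\phi>0$ is \emph{$\gamma$-regular} if $\phi(x)\le e^{\gamma|x-y|}\phi(y)$ for all $x,y$. We always assume that $\gamma\le\gamma_0$, and that either $\phi$ is summable, or $\phi\equiv1$ and $\xi$ has finitely many $1$'s. By the irreducibility of $p$,
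\begin{equation}\label{fc}
\la\phi,|f|\ra\le C\|f\|_\infty\la\phi,c\ra,\qquad f\in\cH .
\end{equation}
Let $S_t$ be the voter semigroup and $\mathcal V$ its generator. Voter duality reads $S_t\sigma_A=\bE\,\sigma_{A_t}$. Let $T$ be an independent exponential time with mean $\tau$, and put
\[
\cG f=\bE\,S_Tf,\qquad U_t=p_t*\sigma,\qquad H=\bE\la\phi,1-U_T^2\ra .
\]

\begin{prop}\label{key}
For every $\gamma$-regular $\phi$, every $\xi$, and every $f\in\cH$ with $|f|\le1$,
\begin{align}
\la\phi,\cG c\ra&=(1+o(1))\frac{\pi\vs^2}{\ell}H,\label{key1}\\
\la\phi,\cG f\ra&=\Theta(f)\la\phi,\cG c\ra-\frac{\pi\vs^2}{\ell^3}\Gamma(f)\,\bE\la\phi,U_T(1-U_T^2)\ra+o(\ell^{-3})H.\label{key2}
\end{align}
\end{prop}

It is essential that the error is proportional to $H$, and so is negligible where one type is absent. This is what will allow us to prove extinction.

\begin{proof}
\emph{Step 1: a bound in terms of $H$.} Let $g(z)=\sum_x\phi(x)\1\{\xi(x)\ne\xi(x+z)\}$. We claim that
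\begin{equation}\label{gz}
g(z)\le C\omega(z)H,\qquad\omega(z)=(1+|z|/\sqrt\tau)e^{\gamma|z|}.
\end{equation}
We have $1-U_t(x)^2=2\sum_{y,y'}p_t(y)p_t(y')\1\{\xi(x+y)\neq\xi(x+y')\}$. Restricting to $T\in[\tau,2\tau]$ gives
\[
H\ge c_0\tau^{-2}\sum_x\phi(x)\sum_{|y|,|y'|\le2\sqrt\tau}\1\{\xi(x+y)\neq\xi(x+y')\}.
\]
Let $|z|\le\sqrt\tau$. If $\xi(x+y)\ne\xi(x+y+z)$, then one of these two values differs from $\xi(x+y')$. Averaging over $|y|,|y'|\le\sqrt\tau$ and summing over $x$ gives $g(z)\le CH$. A general $z$ is a sum of at most $C(1+|z|/\sqrt\tau)$ such steps along a shortest lattice path, and \eqref{gz} follows.

For a finite set or list $B$ of sites, let
\[
\Phi(B)=\sum_x\phi(x)\Big(\prod_{z\in B}\sigma(x+z)-\sigma(x)^{|B|}\Big).
\]
Then $|\Phi(B)|\le CH\sum_{z\in B}\omega(z)$. As $f$ vanishes on both constant states, its even coefficients $f_A$ sum to zero, and so do its odd ones. Therefore
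\begin{equation}\label{dual}
\la\phi,\cG f\ra=\sum_Af_A\,\bE\,\Phi(A_T).
\end{equation}
For $|z|\le\sqrt\tau$, each moment of $\omega(B^z_T)$ stays bounded as $\eps\to0$. By H\"older's inequality, an event of probability $O(\ell^{-7/2})$ contributes $O(\ell^{-13/4})H$ to $\bE\,\Phi(A_T)$. We call such events negligible.

\emph{Step 2: pairs.} The voter model satisfies
\[
\xi_t(y)=p_t*\xi_0(y)+\sum_x\int_0^tp_{t-t'}(y-x)\,dM_{t'}(x),
\]
where the martingales $M(x)$ are orthogonal and $d\la M(x)\ra_t=c_x(\xi_t)dt$. Compute the variances of $\xi_t(0)$ and of $\xi_t(y)-\xi_t(z)$, and average over $t=T$. This gives
\begin{align}
\tfrac14\bE(1-U_T(0)^2)&=\sum_xj_0(x)\,\cG c_x,\label{v1}\\
\cG\1\{\xi(y)\ne\xi(z)\}&=\tfrac14\bE(U_T(y)-U_T(z))^2+\sum_xj(x)\,\cG c_x,\label{v2}
\end{align}
with
\[
j_0(x)=\int_0^\infty e^{-t/\tau}p_t(x)^2dt,\qquad j(x)=\int_0^\infty e^{-t/\tau}(p_t(y-x)-p_t(z-x))^2dt .
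\]
Let $|y|,|z|\le\tau^{1/3}$. The random walk estimates give
\begin{gather*}
\sum_xj_0(x)=(1+o(1))\frac{\ell}{4\pi\vs^2},\qquad\sum_xj(x)=\fa(y-z)+O(\ell\tau^{-1/3}),\\
\sum_x(j_0(x)+j(x))(e^{\gamma|x|}-1)\le C\gamma\sqrt\tau\le C\ell^{-4}.
\end{gather*}
Summing the translates of \eqref{v1} against $\phi$ now gives \eqref{key1}. The first term on the right of \eqref{v2}, summed in the same way, is at most
\[
\bE\sum_x|p_T(x-y)-p_T(x-z)|\,g(x)\le C\tau^{-1/12}H .
\]
Here we used \eqref{gz}, the Cauchy--Schwarz inequality, and the bound $C\tau^{-1/6}$ on the expected $\ell^1$ distance between the two kernels. We conclude that
\begin{equation}\label{pair}
\bE\,\Phi(\{y,z\}_T)=-2\fa(y-z)\la\phi,\cG c\ra+O(\ell^{-5})H .
\end{equation}

\emph{Step 3: even sets.} Let $\mathcal E$ be the event that $\rho\le\sqrt\tau$, that $T>\rho$, and that $A_\rho$ lies within distance $\tau^{1/3}$ of the origin. By \eqref{noncoll}, $\bP(\mathcal E^c)\le C\ell^{-6}$, so $\mathcal E^c$ is negligible. On $\mathcal E$, the time $T-\rho$ is again exponential, and we apply \eqref{pair} to $A_\rho$. By \eqref{a2}, $\bE[\fa(A_\rho);\mathcal E^c]\le C\ell^{-3}$. Together with \eqref{key1}, this gives
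\[
\bE\,\Phi(A_T)=-2\,\bE\,\fa(A_\rho)\,\la\phi,\cG c\ra+o(\ell^{-3})H .
\]
The even sets in \eqref{dual} therefore produce the first term of \eqref{key2}.

\emph{Step 4: odd sets.} Let $t_0=\tau\ell^{-20}$. The following events are negligible:
\begin{itemize}
\item[(a)] $T\notin[\tau\ell^{-4},1/\eps]$, or $|A_{t_0}|\ge5$, or $|B^z_{t_0}|>\ell\sqrt{t_0}$ for some $z\in A$;
\item[(b)] two of the points $B^z_{t_0}$, $z\in A$, are within distance $\ell^{-2}\sqrt{t_0}$;
\item[(c)] $|A_{t_0}|=3$, and two of the three surviving walks meet during $[t_0,1/\eps]$.
\end{itemize}
The first two have probability $O(\ell^{-4})$. For (c), two walks at a displacement $z$ with $|z|\ge\ell^{-2}\sqrt{t_0}$ meet within time $1/\eps$ with probability at most
\[
\int_0^{2/\eps}p_{2t}(z)\,dt\Big/\int_0^{1/\eps}p_{2t}(0)\,dt\le\frac{C\log\ell}{\ell},
\]
while $\bP(|A_{t_0}|=3)\le C\ell^{-3}$.

Off these events, $A_T$ consists of $n=|A_{t_0}|\in\{1,3\}$ walks that have moved freely since time $t_0$. Given $T$ and the past up to $t_0$, and off (a), the law of these free walks at time $T$ is within $O(\ell^{-7})$ of $p_T^{\otimes n}$ in total variation. We may thus replace them, outside one more negligible event, by $n$ independent samples from $p_T$. The same events show that $\bP(n=3)=\bP(|A_{1/\eps}|\ge3)+O(\ell^{-7/2})$. Hence
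\[
\bE\,\Phi(A_T)=\bE\la\phi,U_T-\sigma\ra+\bP(|A_{1/\eps}|\ge3)\,\bE\la\phi,U_T^3-U_T\ra+o(\ell^{-3})H .
\]
The first term cancels in \eqref{dual}, and the second produces the second term of \eqref{key2}.
\end{proof}

\section{The proof of Theorem~\ref{kimura}}\label{sec:kimura}

\subsection{The corrected mass}

Let $\cL$ be the generator of \eqref{rates}, and let $D_yX$ denote the change in $X$ when the site $y$ flips. For $f\in\cH$ with $|f|\le C$, set
\begin{equation}\label{X}
X=\la\phi,\xi+\eps\tau\cG f\ra .
\end{equation}
Since $\tau\mathcal V\cG f=\cG f-f$, we have
\begin{equation}\label{LX}
\cL X=\la\phi,\Delta\xi\ra+\eps\la\phi,F-f+\cG f\ra+\eps^2\tau\sum_yr_yD_y\la\phi,\cG f\ra .
\end{equation}
By duality,
\begin{equation}\label{infl}
|D_y\la\phi,\cG f\ra|\le C\sum_x|\phi(x)|\sum_{z\in\Lambda}\bP(x+B^z_T=y).
\end{equation}
These two formulas hold for any summable $\phi$. If $\phi$ is $\gamma$-regular, the right side of \eqref{infl} is at most $C\phi(y)$. In that case \eqref{fc} bounds the last term of \eqref{LX} by $C\eps\ell^{-12}\la\phi,c\ra$, and
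\begin{equation}\label{jump}
D_yX=(1+O(\ell^{-12}))\,\phi(y)(1-2\xi(y)).
\end{equation}
The correction vanishes on the constant states. Thus, with $Z=\sum_x\phi(x)$ and $Y=Z-X$ when $Z<\infty$,
\begin{equation}\label{XY}
X=(1+O(\ell^{-12}))\la\phi,\xi\ra,\qquad Y=(1+O(\ell^{-12}))\la\phi,1-\xi\ra .
\end{equation}

\subsection{The lower bound}

Take $\phi(x)=e^{-\gamma|x|}$ with $0<\gamma\le\eps^2$. Summation by parts gives $|\la\phi,\Delta\xi\ra|\le C\gamma\la\phi,c\ra$. Let
\[
\theta=\Theta-(|\Gamma|+\eta/2)\ell^{-2},\qquad f=F-\theta c .
\]
Since $|U_T|\le1$, Proposition~\ref{key} shows that $\la\phi,\cG f\ra\ge0$ for small $\eps$. Then \eqref{LX} gives
\begin{equation}\label{drift}
\cL X\ge\eps(\theta-C\ell^{-12})\la\phi,c\ra
\end{equation}
in every configuration. Let $\kappa=2\eps(\theta-\eta\ell^{-2}/4)>0$. By \eqref{jump}, \eqref{fc} and $\phi\le1$,
\[
e^{\kappa X}\cL e^{-\kappa X}\le-\kappa\cL X+\tfrac12\kappa^2(1+C\ell^{-12})\la\phi,c\ra\le0 .
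\]
Hence $e^{-\kappa X_t}$ is a supermartingale.

If $\xi(x)\ne\xi(0)$, then a shortest lattice path from $0$ to $x$ contains a site $y$ that disagrees with one of its nearest neighbors, and $\phi(x)=\phi(y)\phi(x-y)$. Summing over $x$ and using \eqref{fc}, we get
\begin{equation}\label{cheeger}
\min(X,Y)\le CZ\la\phi,c\ra .
\end{equation}
By \eqref{drift}, it follows that
\begin{equation}\label{mu}
\cL Y\le-\mu\min(Y,Z-Y)
\end{equation}
for some $\mu>0$ that depends on $\eps$ and $\gamma$. So $Y_t$ converges almost surely, and its limit is $0$ or $Z$.

For each integer $n$, the process $e^{\mu t}Y_t$, run from time $n$ until $Y$ exceeds $Z/2$, is a nonnegative supermartingale. Therefore $Y_t=O(e^{-\mu t})$ almost surely on the event $\{Y_t\to0\}$. A zero at $x$ forces $Y\ge\phi(x)/2$, so the $1$'s take over on this event. On its complement $X_t\to0$, which has probability at most $e^{-\kappa X_0}$. Letting $\gamma\to0$ and using \eqref{XY} gives the lower bound of the theorem.

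The same argument shows that the takeover probability is at least $1-e^{-2\eps\theta_-}$ from every state that contains a $1$. By L\'evy's zero-one law, the $1$'s take over almost surely on the event that they never vanish. Infinitely many $1$'s cannot vanish in finite time, because the rates are bounded. This proves the conclusion of Theorem~\ref{main}(i).

\subsection{The upper bound}

Now take $\phi\equiv1$, $\theta=\Theta+(|\Gamma|+\eta/2)\ell^{-2}$, $f=F-\theta c$ and $\kappa=2\eps(\theta+\eta\ell^{-2}/4)$. This time $\la\phi,\cG f\ra\le0$, and the same computation shows that $e^{-\kappa X_t}$ is a bounded submartingale. It tends to $1$ if the $1$'s vanish and to $0$ if they take over. Thus they vanish with probability at least $e^{-\kappa X_0}\ge e^{-2\eps\theta_+n}$. \qed

\section{A reaction-diffusion limit}\label{sec:rd}

In the cases of Theorem~\ref{main} that remain, $\ell^2\Theta$ is bounded. It is enough to prove the theorem for the tail of any sequence $\eps\to0$, with $r$ depending on $\eps$, along which
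\[
2\pi\vs^2\ell^2\Theta\to a_1,\qquad2\pi\vs^2\Gamma\to a_3 .
\]
Indeed, a sequence of counterexamples would have such a subsequence. We fix such a sequence and put
\[
h(u)=(1-u^2)(a_1-a_3u),\qquad N=\lceil(\ell^3/\eps)^{1/2}\rceil,\qquad s=\tau/\ell .
\]
Proposition~\ref{key} then says that, for $\gamma$-regular $\phi$,
\begin{equation}\label{react}
2\eps\la\phi,\cG F\ra=N^{-2}\bE\la\phi,h(U_T)\ra+o(N^{-2})H .
\end{equation}
A general summable $\phi$ is within $C\|\nabla\phi\|_1/\gamma_0$, in $\ell^1$, of its convolution with the normalized kernel $e^{-\gamma_0|x|}$. That convolution is a combination of regular weights. Hence
\begin{equation}\label{react2}
2\eps\la\phi,\cG F\ra=N^{-2}\bE\la\phi,h(U_T)\ra+o(N^{-2})\|\phi\|_1+O(\eps\gamma_0^{-1}\|\nabla\phi\|_1).
\end{equation}

Let $Q(a)=[-a,a]^2$. We call a spin process \emph{correct in $Q$} if the sites of $Q$ flip at the rates \eqref{rates}, while the other sites flip, one at a time, at arbitrary adapted rates in $[0,2]$. Define the local average
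\[
V_t(x)=\sum_{|y|\le N}p_{2s}(y)\sigma_t(x+y).
\]
It differs from $p_{2s}*\sigma_t$ by $o(1)$. Let $u_t$, with values in $[-1,1]$, solve
\begin{equation}\label{lat}
\partial_tu=\Delta u+N^{-2}h(u),\qquad u_0=V_0 .
\end{equation}

\begin{prop}\label{hydro}
Given $t_*,\delta>0$, the following holds for all large $K$ and every $n$. For any process that is correct in $Q(KN)$, and uniformly in its initial state, with probability $1-O(\ell^{-n})$,
\[
|V_t(x)-u_t(x)|\le\delta\qquad\text{for all }x\in Q(KN/4),\ t\le t_*N^2 .
\]
\end{prop}

\begin{proof}
Here $C$ may depend on $t_*$ but not on $K$, and the $o(1)$ terms are taken with $K$ fixed. Let $\bar u$ solve the equation in \eqref{lat} with $\bar u_0=\sigma_0$. Duhamel's formula and Gronwall's inequality give
\[
p_{2s}*\bar u_t=u_t+o(1),\qquad\|\nabla\bar u_t\|_\infty\le Ct^{-1/2}.
\]
Let $0\le\chi\le1$ be a smooth cutoff on the scale $KN$, equal to one on $Q(KN/2)$ and supported in $Q(3KN/4)$. It suffices to bound
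\[
e(t)=\|p_{2s}*(\chi(\sigma_t-\bar u_t))\|_\infty .
\]

Fix a site $x$ and an integer $j\ge1$ with $(j-1)s\le t_*N^2$. For $t\le js$, put
\[
\phi_t(y)=\chi(y)p_v(x-y),\qquad v=(j+1)s-t\ge s .
\]
Then $\|\phi_t\|_1\le1$, and
\[
\|\nabla\phi_t\|_1\le\frac C{\sqrt v},\qquad\|\partial_t\phi_t\|_1+\|\phi_t\|_2^2\le\frac Cv,\qquad\|(\partial_t+\Delta)\phi_t\|_1\le\frac C{KN\sqrt v}.
\]
Note that $\int dt/v\le C\log\ell$. Apply Dynkin's formula to $\la\phi_t,\sigma_t+2\eps\tau\cG F\ra$, using \eqref{LX} with $f=F$ and \eqref{react2}. The error terms are bounded, for every realization, as follows.
\begin{itemize}
\item The correction and its time derivative contribute $O(\eps\tau\log\ell)$.
\item The last term of \eqref{LX} contributes $O(\eps^2\tau N^2)=O(\ell^{-9})$.
\item The errors in \eqref{react2} contribute $o(1)+O(\eps N/\gamma_0)$, and $\eps N/\gamma_0=O(\ell^{-1/2})$.
\item Flips outside $Q(KN)$ affect only the correction. By \eqref{infl}, their drift contributes at most $CN^2e^{-c_0N/\sqrt\tau}=o(1)$.
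\item The term $(\partial_t+\Delta)\phi_t$ contributes $O(1/K)$.
\end{itemize}
Subtracting the corresponding identity for $\bar u$, we get
\[
\la\phi_t,\sigma_t-\bar u_t\ra=M_t+O(1/K)+o(1)+N^{-2}\int_0^t\bE\la\phi_{t'},h(p_T*\sigma_{t'})-h(\bar u_{t'})\ra\,dt',
\]
where $M=M^{x,j}$ is a martingale. If $2s\le T\le\tau\ell$ and $t'\ge\tau\ell^2$, then
\[
\chi\,|p_T*\sigma_{t'}-\bar u_{t'}|\le e(t')+C\sqrt T/N+C\sqrt{T/t'}=e(t')+o(1).
\]
The other values of $T$ and $t'$ contribute $o(1)$. Thus
\begin{equation}\label{gron}
|\la\phi_t,\sigma_t-\bar u_t\ra|\le|M_t|+\frac CK+o(1)+CN^{-2}\int_0^te(t')\,dt' .
\end{equation}

We next bound $M$. Let $y$ be in the support of $\chi$. Dynkin's formula for $S_{\sqrt\tau-t'}c_y(\xi_{t+t'})$, together with duality and \eqref{noncoll}, gives
\[
\E[c_y(\xi_{t+\sqrt\tau})\mid\mathcal F_t]\le\|S_{\sqrt\tau}c\|_\infty+C\eps\sqrt\tau+o(1/\ell)\le C/\ell .
\]
The $o(1/\ell)$ term accounts for the sites outside $Q(KN)$. By \eqref{infl},
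\[
d\la M\ra_t\le C\sum_y\phi_t(y)^2(c_y+\eps)\,dt+C(\eps\tau)^2\|\phi_t\|_2^2\,dt .
\]
Hence, from any time on, the conditional expectation of the remaining bracket is at most $C\sqrt\tau/s+C\ell^{-1}\log\ell$. Iterating this bound gives $\E\la M\ra_{js}^m\le C_m(\ell^{-1}\log\ell)^m$ for every $m$. The jumps of $M$ are $O(1/s)$. By Burkholder's inequality, $\Pm(\sup|M|>\ell^{-1/4})$ is $O(\ell^{-m})$ for every $m$.

Let $x$ range over a grid of mesh about $\sqrt s/\ell$ in $Q(2KN)$. The number of pairs $(x,j)$ is a power of $\ell$. So, with probability $1-O(\ell^{-n})$, all these martingales stay below $\ell^{-1/4}$. For $t\in[(j-1)s,js]$, the left side of \eqref{gron} equals $|p_v*(\chi(\sigma_t-\bar u_t))(x)|$ with $v\in[s,2s]$. This function of $x$ has Lipschitz constant $Cs^{-1/2}$ and is $o(1)$ outside $Q(2KN)$, and its supremum is at least $e(t)$. Gronwall's inequality now gives $e(t)\le C/K+o(1)$.
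\end{proof}

Consider the limiting equation
\begin{equation}\label{pde}
\partial_tw=\tfrac12\vs^2\nabla^2w+h(w).
\end{equation}
We call $u_*\in(-1,1)$ a \emph{spreading level} if $h(u_*)>0$ and there is a solution with the following two properties. Its initial condition is smooth, takes values in $[-1,u_*]$, and equals $-1$ outside a compact set. Moreover, $\liminf_{t\to\infty}\min_{Q(a)}w(t,\cdot)>u_*$ for every $a$.

We need two classical facts \cite{AW}. First, if $h'(-1)>0$ and $h>0$ on $(-1,u^*)$, then every solution that is not identically $-1$ has $\liminf w\ge u^*$, locally uniformly. Second, suppose that $h$ is bistable with positive integral. Then a solution that starts above the interior zero of $h$, by a fixed amount and on a large enough ball, tends to $1$ locally uniformly. These facts and the comparison principle for \eqref{pde} show that
\begin{align}
&\text{if }|a_1|<a_3,\text{ every }u_*\in(-1,a_1/a_3)\text{ is a spreading level};\label{S1}\\
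&\text{if }a_3<0<a_1,\text{ then }u_*=1/2\text{ is a spreading level}.\label{S2}
\end{align}

\begin{lemma}\label{spread}
Let $u_*$ be a spreading level. There are $t_*>0$ and integers $R_0$ and $K\ge R_0+2$ with the following property, for every $n$. If a process is correct in $Q(KN)$ and $V_0\ge u_*$ on $Q(R_0N)$, then with probability $1-O(\ell^{-n})$,
\[
V_{t_*N^2}\ge u_*\ \text{ on }Q((R_0+1)N),\qquad V_t\ge u_*-\tfrac14\ \text{ on }Q(N)\text{ for all }t\le t_*N^2 .
\]
\end{lemma}

\begin{proof}
Let $w$ be as in the definition, with $w(0,\cdot)=-1$ outside $Q(R_1)$. Choose $t_*$ and $\delta<1/8$ so that $w(t_*,\cdot)\ge u_*+2\delta$ on $Q(R_1+1)$. The function $w(t/N^2,x/N)$ solves the equation in \eqref{lat} up to an error $o(N^{-2})$. Comparing $u$ with its translates shows that, for any $R_0\ge R_1$, we have $u_{t_*N^2}\ge u_*+2\delta-o(1)$ on $Q((R_0+1)N)$.

Since $h(u_*)>0$, the function $(u_*-u)_+$ is a subsolution of $\partial_t-\Delta-CN^{-2}$. If $R_0$ is large, it is therefore at most $1/8$ on $Q(N)$ up to time $t_*N^2$. Now apply Proposition~\ref{hydro}.
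\end{proof}

\section{The proof of Theorem~\ref{main}: takeover}\label{sec:take}

Theorem~\ref{kimura} covers the case $\ell^2\Theta\ge|\Gamma|+\eta/2$. If this fails under the hypothesis of part (i), then $\Gamma<-\eta/2$ and $\eta\le\ell^2\Theta\le C$. We may therefore assume that $a_3<0<a_1$, and use Lemma~\ref{spread} with $u_*=1/2$.

\subsection{Time steps}

Let $k_0=\lceil\ell^2\rceil$, $L=k_0N$ and $t_1=6k_0t_*N^2$. Tile $\Z^2$ by the blocks $Li+[0,L)^2$, $i\in\Z^2$, and measure the distance between blocks by that between their indices. A block is \emph{pure} if all its sites have type $1$.

\begin{lemma}\label{block}
(a) If a block is pure at time $0$, then it and its four neighbors are pure at time $t_1$ with probability $1-O(\ell^{-9})$.

(b) Let $j\ge\ell^4$. If all blocks at distance less than $j$ from a given block are pure at time $0$, then that block stays pure during $[0,t_1]$ with probability at least $1-e^{-j}$.
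\end{lemma}

These bounds hold whatever the rest of the configuration is, so no independence between blocks will be needed. We first use the lemma, and prove it afterwards.

\subsection{A good event and its consequences}

Let $\psi(i)=e^{-|i|/\ell^4}$ and $Z=\sum_i\psi(i)$. Let $Y_k$ be the total weight of the blocks that are not pure at time $kt_1$. Let $\partial_k$ be the set of those among them that have a pure neighbor.

By Lemma~\ref{block}(a), the expected weight that becomes pure in the next step is at least $(1-o(1))\psi(\partial_k)$. To bound the weight that is lost, assign each pure block to a nearest impure one. That block lies in $\partial_k$, and at distance $j$ the two weights differ by a factor of at most $e^{j/\ell^4}$. Both parts of the lemma then bound the expected loss by
\[
C\psi(\partial_k)\Big(\ell^8\cdot\ell^{-9}+\sum_{j\ge\ell^4}je^{-j/2}\Big)=o(1)\psi(\partial_k).
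\]
The argument for \eqref{cheeger} gives $\min(Y_k,Z-Y_k)\le CZ\psi(\partial_k)$. Hence, for some $\mu\in(0,1)$,
\[
\E[Y_{k+1}\mid\mathcal F_{kt_1}]\le Y_k-\mu\min(Y_k,Z-Y_k).
\]
This is \eqref{mu} in discrete time. As before, $Y_k$ tends to $0$ or $Z$, and in the first case it does so exponentially fast. The first case has probability at least $1-Y_0/Z$. In that case there is $v>0$ such that all blocks with $|i|\le vk$ are pure at time $kt_1$, for all large $k$. By Lemma~\ref{block}(b) and the Borel--Cantelli lemma, those with $|i|\le vk/2$ then stay pure during $[kt_1,(k+1)t_1]$, for all large $k$. So the $1$'s take over with probability at least $1/Z$ as soon as one block is pure.

A site with a $p$-neighbor of the other type flips at a rate bounded below, and $p$ is irreducible. Thus a single $1$ makes its block pure in unit time with a probability that is bounded below, uniformly in the rest of the configuration. L\'evy's zero-one law completes the proof of Theorem~\ref{main}(i), as in Section~\ref{sec:kimura}. \qed

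\subsection{Proof of Lemma~\ref{block}}

For (a), move the origin to the center of the block. Then $V_0\ge1/2$ on $Q(R_0N)$. Apply Lemma~\ref{spread} around the points of $N\Z^2\cap Q(6L)$ at the times $kt_*N^2$, $k<6k_0$. There are $O(\ell^6)$ applications, so all those whose hypothesis holds succeed with probability $1-O(\ell^{-9})$. On that event, by induction, $V\ge1/2$ on $Q((R_0+k)N)$ at time $kt_*N^2$, and
\begin{equation}\label{sparse}
V_t\ge1/4\quad\text{on }Q(5L)
\end{equation}
for $5t_1/6\le t\le t_1$.

It remains to remove the last $0$'s. Fix $x_0\in Q(2L)$, and let $\phi(x)=e^{-\gamma_1|x-x_0|/N}$ with a small constant $\gamma_1$. By the convexity of the norm, $\Delta\phi\le C\gamma_1^2N^{-2}\phi$. Let $Y$ be as in \eqref{XY}, with $f=F$.

Suppose that \eqref{sparse} holds, and that $2s\le T\le\tau\ell$. Then $U_T\ge0$ on $Q(4L)$, and hence $h(U_T)\ge a_1(1-U_T)$ there. The other values of $T$ have probability $o(1)$, and we always have $h(U_T)\ge-C(1-U_T)$. Moreover, for any set $I$ of times,
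\[
\bE[\la\phi,1-U_T\ra;T\in I]=2(\bP(T\in I)+o(1))\la\phi,1-\xi\ra .
\]
In particular $H\le CY$. We also have $\la\phi,c\ra\le CY$, and the total weight outside $Q(4L)$ is at most $e^{-c_0\ell^2}$. Now \eqref{LX} and \eqref{react} give, while \eqref{sparse} holds,
\[
\cL Y\le N^{-2}(C\gamma_1^2-a_1+o(1))Y+Ce^{-c_0\ell^2}.
\]
Choose $\gamma_1$ so that $C\gamma_1^2<a_1/2$, and let $\vartheta$ be the first time after $5t_1/6$ at which \eqref{sparse} fails. Since $Y\le CN^2=e^{O(\ell)}$, we get $\E[Y_{t_1};\vartheta>t_1]\le e^{-c_0\ell^2}$, with a smaller $c_0$. A zero at $x_0$ forces $Y\ge1/2$. Summing over the $e^{O(\ell)}$ choices of $x_0$ proves (a).

For (b), let $x_0$ be in the given block and $\phi(x)=e^{-|x-x_0|/N}$. As $|F|\le\sum_{z\in\Lambda}(1-\xi(z))$, we have $\cL\la\phi,1-\xi\ra\le C\eps\la\phi,1-\xi\ra$. Also, $\eps t_1\le C\ell^5$, and there are no zeros within distance $(j-2)L$ of $x_0$ at time $0$. By the maximal inequality for supermartingales, $x_0$ becomes $0$ before time $t_1$ with probability at most
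\[
e^{C\ell^5}\la\phi,1-\xi_0\ra\le CN^2e^{C\ell^5-(j-2)\ell^2/2}.
\]
For $j\ge\ell^4$, the sum of these bounds over the block is less than $e^{-j}$. \qed

\section{The proof of Theorem~\ref{main}: coexistence}\label{sec:coex}

Under the hypothesis of part (ii), we have $|a_1|<a_3$. By \eqref{S1}, we may choose a spreading level $u_*<0$. Let $R_0,t_*,K$ be as in Lemma~\ref{spread}. Call $j\in\Z$ \emph{good at step $k$} if $V\ge u_*$ on $(jN,0)+Q(R_0N)$ at time $kt_*N^2$. Say that $(j,k)$ \emph{fails} if $j$ is good at step $k$ but one of $j\pm1$ is not good at step $k+1$. The next lemma takes the place of the usual monotone restriction to a box.

\begin{lemma}\label{product}
There is $\delta_\eps\to0$ with the following property. If $j_1,\dots,j_m$ are at mutual distances greater than $3K$, then, given $\mathcal F_{kt_*N^2}$, all the $(j_i,k)$ fail with probability at most $\delta_\eps^m$.
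\end{lemma}

\begin{proof}
Take $k=0$. Let $Q=Q(KN)$ and $Q'=Q(KN+R)$. For $\zeta\in\{0,1\}^{Q'}$, let $\Upsilon(t,\zeta)$ solve the finite system of ordinary differential equations
\[
-\partial_t\Upsilon=\sum_{y\in Q}(c_y+\eps r_y)D_y\Upsilon+2\sum_{y\in Q'\setminus Q}(D_y\Upsilon)_+ .
\]
The terminal value, at time $t_*N^2$, is the indicator that one of $\pm1$ is not good. This event depends only on $\zeta$.

Consider the Markov chain in which $y\in Q'\setminus Q$ flips at rate $2\cdot\1\{D_y\Upsilon>0\}$, the sites of $Q$ flip at the rates \eqref{rates}, and all other sites are frozen. The function $\Upsilon$ is the probability of the terminal event for this chain. The chain is correct in $Q$, so Lemma~\ref{spread} gives $\Upsilon(0,\zeta)\le\delta_\eps$ whenever $0$ is good in $\zeta$.

For the true process we have $(\partial_t+\cL)\Upsilon\le0$, because all rates lie in $[0,2]$. The translates of $\Upsilon$ to the points $(j_iN,0)$ depend on disjoint sets of sites. Each flip changes at most one of them, so their product is a nonnegative supermartingale. This proves the lemma.
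\end{proof}

We use the following fact about oriented percolation on $\{(j,k):j+k\text{ even},\ k\ge0\}$, see \cite[Section 4]{D95}. For each $M_0$ there is $\delta>0$ with this property: if any $m$ sites at mutual sup-distances greater than $M_0$ are all closed with probability at most $\delta^m$, then, for all large $k$, an open path joins level $0$ to $(0,2k)$ with probability at least $9/10$. By Lemma~\ref{product} and successive conditioning, this applies when the failed sites are declared closed.

Start the process from the checkerboard configuration. Then $V_0=o(1)$, so every $j$ is good at step $0$. Hence $0$ is good at step $2k$ with probability at least $9/10$ for all large $k$. In that case $Q((R_0+1)N)$ contains a $1$.

The same argument applies with the types exchanged. Thus some fixed box contains both types with probability at least $4/5$ at all large multiples of one time step. By symmetry the two types may be given a common step, since $t_*$ can be any large number in the proof of Lemma~\ref{spread}. As the rates are bounded, the probability that the box contains both types is bounded below at all large times.

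Average the law of the process over time and over the two checkerboards, and take a weak limit. The limit is stationary, translation invariant, and not concentrated on the constant states. These states are absorbing, so we may remove their mass and normalize. Under the resulting law both types occur infinitely often. This proves Theorem~\ref{main}(ii). \qed

\section{The proofs of the corollaries}\label{sec:ex}

By \eqref{consts}, $\Theta(f)$ depends only on the part of $f$ that is even under the exchange of types, and
\[
\Theta(\1\{\xi(y)\ne\xi(z)\})=\fa(y-z).
\]
Since $\Delta\fa=\delta_0$ and $\fa(0)=p(0)=0$, we have $P\fa(0)=P^2\fa(0)=1$.

\begin{proof}[Proof of Corollary~\ref{games}]
After enlarging $R$, the rates have the form \eqref{rates} with $\eps=Cw$, and
\[
\eps F=w\big[P(\xi\pi)(0)-P\xi(0)\,P\pi(0)\big]+O(w^2).
\]
Write $G_{ij}=g_0+\mathsf bj-\mathsf ci+g_1(2i-1)(2j-1)$. The term $g_0$ does not contribute to the bracket, and the term $g_1$ contributes an odd function. For $\pi=(\mathsf bP-\mathsf c)\xi$, the bracket is an even quadratic form in $\xi$. We may therefore replace each product $\xi(y)\xi(z)$ in it by $-\frac12\1\{\xi(y)\ne\xi(z)\}$. Up to $O(w^2)$, this gives
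\[
2\eps\Theta=w\,(P^2-I)(\mathsf bP-\mathsf c)\fa(0)=w\,(P+I)(\mathsf bP-\mathsf c)\delta_0(0)=w(\mathsf bq-\mathsf c)=wS .
\]
Now apply Theorem~\ref{kimura}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lv}]
Here
\[
\eps F=(\alpha_0-1)(1-\xi(0))n_1^2-(\alpha_1-1)\xi(0)n_0^2 .
\]
The functions $(1-\xi(0))\xi(y)\xi(z)$ and $\xi(0)(1-\xi(y))(1-\xi(z))$ have the same even part, namely
\[
\tfrac14\big[\1\{\xi(0)\ne\xi(y)\}+\1\{\xi(0)\ne\xi(z)\}-\1\{\xi(y)\ne\xi(z)\}\big].
\]
Hence $\eps\Theta=\frac14(\alpha_0-\alpha_1)(2P\fa(0)-P^2\fa(0))=\frac14(\alpha_0-\alpha_1)$. The cubic part of $\eps F$ is
\[
\tfrac18(2-\alpha_0-\alpha_1)\sum_{y\ne z}p(y)p(z)\sigma(0)\sigma(y)\sigma(z),
\]
so that $\eps\Gamma=\beta/4+o(\eps)$. Now apply Theorem~\ref{main}.
\end{proof}

\end{document}
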